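\documentclass[12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lop}{\Lambda_{\mathrm{op}}}
\newcommand{\Llin}{\Lambda_{\mathrm{lin}}}
\newcommand{\Lrow}{\Lambda_{\mathrm{row}}}
\newcommand{\Lmax}{\Lambda_{\mathrm{max}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title{Sharp Gaussian Approximation for High-Dimensional $U$-statistics without Covariance Restrictions}
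\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the error of Gaussian approximation over rectangles for high-dimensional $U$- and $V$-statistics. The observations need only be independent, the kernels may depend on the indices and on the sample size, and the covariance matrix may be singular. For second-order statistics the bound is linear in the operator norm of the kernel and in three envelopes. It implies the main theorem of Imai (2025), contains none of the fourth-moment sums of that theorem, and squares its rate, up to logarithms, in standard applications. None of its four logarithmic exponents can be lowered. We deduce it from a theorem for statistics of any fixed order. For sums of independent vectors in $\R^p$ with entries bounded by $B$, we obtain the optimal bound $CB\,\E\|Z\|_\infty\log p$, which settles a conjecture of Chernozhukov, Chetverikov, Kato and Koike (2026).
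\end{abstract}

\section{Introduction}

Simultaneous tests and confidence regions require the probability that a $p$-dimensional statistic $W$ falls in a rectangle, often with $p$ far larger than the sample size $n$. Since \citet{CCK13}, the usual approach has been to replace $W$ by a Gaussian vector $Z$ with the same covariance. Bounds on the resulting error are most useful when they do not restrict that covariance, because statistics computed for neighbouring bandwidths or overlapping sets of instruments are almost collinear.

Such bounds were obtained for non-degenerate $U$-statistics by \citet{Chen18} and for homogeneous sums by \citet{Koike23}. The works closest to ours are \citet{IK25} and \citet{Imai25}, in which neither Hoeffding component has to dominate. The second allows non-identical distributions and index-dependent kernels, and so covers weighted and two-sample statistics. Both bound the error by the \emph{fourth root} of certain fourth-moment sums. This gives at best $n^{-1/4}$, and it gives $K^{-1/4}$ for a quadratic form in a projection of rank $K$. See also \citet{CaiHu26}, who pass through a Gaussian chaos.

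For sums of independent vectors, the rate $n^{-1/4}$ of \citet{CCKK22} was recently improved to $n^{-1/3}$ by \citet{GZ26}, and then to $n^{-1/2}$ by \citet{LM26} and \citet{CCKK26}, all up to logarithms. For unit variances and summands with entries bounded by $B$, the last paper proves the bound
\begin{equation}\label{eq:cckk}
CB\,\E\|Z\|_\infty\log(ep)\,\Big\{1+\log_+\frac1{B\sqrt{\log(ep)}}\Big\}^{1/2}.
\end{equation}
Its authors show that the last factor can be capped at $\sqrt{\log(ep)}$ and that the remaining factors are necessary. They conjecture that the last factor can be deleted. Bounds without it were known for non-degenerate covariance matrices \citep{AL26} and under a pairwise correlation gap \citep{CCKK26}.

This paper gives the sharp rate for $U$-statistics. In Theorem~\ref{thm:second}, all fourth-moment sums and contractions in the bound of \citet{Imai25} are replaced by a single operator norm. The new bound is never larger than the old one, up to a universal constant, and Proposition~\ref{prop:lower} shows that each of its logarithmic exponents is optimal. Theorem~\ref{thm:general} treats every fixed order. Theorem~\ref{thm:sum} proves the conjecture on \eqref{eq:cckk}.

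On the technical side, we borrow several ideas from the work on sums. The first derivatives $u_j$ of a smoothed orthant indicator are, up to sign, log-concave, so its third derivatives are controlled by a Fisher information. This is the facet sensitivity of \citet{LM26}, which builds on \citet{GZ26}. Logistic smoothing and thin-layer estimates in the manner of \citet{Naz03} are used by \citet{CCKK26}. We add two ingredients. First, we evaluate the smoothed indicator not at $x$ but at the solution of $z=x+\eps\log u(z)$. This entropy correction produces a Fisher information term of either sign, as we choose, and that term absorbs the interpolation error. The usual divergent integral $\int dt/t$ therefore never appears. Second, we prove a Stein identity for Hoeffding decompositions whose error is an operator norm times the same Fisher information. It uses resampling as in \citet{DP17}, and the operator norm plays a role like that in the second-order Poincar\'e inequalities of \citet{Cha09}.

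\paragraph{Organization:} Section~\ref{sec:setup} gives the setting and Section~\ref{sec:main} the results. Sections~\ref{sec:weighted} and~\ref{sec:two} contain applications, and Section~\ref{sec:concl} lists what remains open. The proofs are in the Supplementary Materials.

\paragraph{Notations:} We write $[m]=\{1,\dots,m\}$, $e_j$ for the $j$-th unit vector and $\one=\sum_je_j$. Inequalities between vectors are coordinatewise, $|\cdot|$ is the Euclidean norm, and $\partial_d$ is the derivative in direction $d$. For symmetric matrices, $A[v]=v^\top Av$, $\langle A,B\rangle=\operatorname{tr}(AB)$, and $\preceq$ is the positive semidefinite order. Constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend at most on the order $r$ of the statistic unless stated otherwise.

\section{Setup}\label{sec:setup}

Let $n\ge2$ and $p\ge3$. Let $X=(X_1,\dots,X_n)$ have independent entries with values in arbitrary measurable spaces. For $I\subset[n]$, the operator $\E_I$ integrates out $X_I=(X_i)_{i\in I}$. We consider a square-integrable random vector in $\R^p$ with Hoeffding decomposition
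\begin{equation}\label{eq:W}
W=\sum_{1\le|I|\le r}\xi_I(X_I),\qquad \E_i\xi_I=0\quad(i\in I).
\end{equation}
The coordinates of $\xi_I$ are $\xi_{I,j}$. Rescaling coordinates preserves rectangles, so we assume $\Var W_j=1$ for all $j$. Let $\Sigma=\Cov W$, let $Z\sim N(0,\Sigma)$ be independent of $X$, and put
\[
\rho(W,Z)=\sup_{A\text{ rectangle}}|\pr(W\in A)-\pr(Z\in A)|,\qquad g=\E\|Z\|_\infty .
\]
Then $\sqrt{2/\pi}\le g\le\sqrt{2\log(2p)}$. Nothing else is assumed about $\Sigma$.

\paragraph{Second-order $U$- and $V$-statistics:} Let $W_j$ be the standardization of $\sum_{i<m}\psi_{j,(i,m)}(X_i,X_m)$, whose standard deviation is $\sigma_j>0$. Here $\psi_{j,(m,i)}(y,x)=\psi_{j,(i,m)}(x,y)$. Then \eqref{eq:W} holds with $r=2$ and
\[
\xi_{i,j}=\sigma_j^{-1}\sum_{m\ne i}(1-\E_i)\E_m\psi_{j,(i,m)},\qquad
\xi_{im,j}=\sigma_j^{-1}(1-\E_i)(1-\E_m)\psi_{j,(i,m)}.
\]
Weights and sample labels can be absorbed into the kernels. For a $V$-statistic, the centered diagonal terms are added to $\xi_i$. All results below therefore apply to $V$-statistics as well.

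\section{Main Results}\label{sec:main}

\subsection{Gaussian Approximation for Second-Order $U$- and $V$-statistics}

Let $r=2$. Define the operator norm
\[
\Lop=\max_{j\in[p]}\sup\Big\{\sum_{i\ne m}\E[\xi_{im,j}f_i(X_i)f'_m(X_m)]:\ \sum_i\E f_i^2\le1,\ \sum_m\E (f'_m)^2\le1\Big\}.
\]
For $q\in(2,\infty]$, define the envelopes
\begin{gather*}
\Llin=n^{1/q}\Big\|\max_{i,j}|\xi_{i,j}|\Big\|_{L^q},\qquad
\Lmax=n^{1/q}\Big\|\max_{i\ne m,\,j}|\xi_{im,j}|\Big\|_{L^q},\\
\Lrow=n^{1/q}\Big\|\max_{i,j}\Big(\sum_{m\ne i}\E_m\xi_{im,j}^2\Big)^{1/2}\Big\|_{L^q}.
\end{gather*}

\begin{theorem}\label{thm:second}
There is a universal constant $C$ such that, for every $q\in(2,\infty]$,
\begin{equation}\label{eq:second}
\rho(W,Z)\le Cg\Big\{\Lop\log(np)+\Llin\log(np)+\Lrow\log^{3/2}(np)+\Lmax\log^2(np)\Big\}.
\end{equation}
\end{theorem}

For $q=\infty$, the expression in braces is the non-Gaussian part of the Bernstein-type deviation bound of \citet{GLZ00} at level $\log(np)$, together with that of the linear part. The factor $g$ bounds the density of the Gaussian maximum.

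\begin{rmk}[Comparison with \citet{Imai25}]
In the notation of Theorem~3.1 of that paper,
\[
\Delta^{(2)}_{2,q}(1)=\Llin^4\log(np),\quad \Delta^{(5)}_{2,q}(2)=\Lrow^4\log^3(np),\quad\Delta^{(4)}_{2,q}(2)=\Lmax^4\log^5(np).
\]
Since $g\lesssim\sqrt{\log(np)}$, the last three terms of \eqref{eq:second} are dominated by terms of that theorem. For the first term, let $T_j$ be the self-adjoint operator on $\bigoplus_iL^2(X_i)$ with kernels $\xi_{im,j}$. Then $\|T_j\|^4\le\|T_j^2\|_{\rm HS}^2$. The off-diagonal blocks of $T_j^2$ contribute at most $\Delta_1^{(0)}$. Its $i$-th diagonal block is positive semidefinite with trace $\sum_{m}\E\xi_{im,j}^2$. Hence
\[
\Lop^4\le\Delta_1^{(0)}+\Delta_{2,*}^{(2)}(2)/\log^2(np).
\]
So Theorem~\ref{thm:second} implies that theorem for every $q\in[4,\infty]$, and all other terms there can be deleted. For example, i.i.d.\ observations and uniformly bounded, uniformly non-degenerate kernels $\psi_j$ give $\rho(W,Z)=O(g\log(np)/\sqrt n)$.
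\end{rmk}

\begin{proposition}[Sharpness]\label{prop:lower}
Let $q=\infty$, and let $\mathsf T$ be the first, second, third or fourth term in the braces of \eqref{eq:second}. Put $k=0,1,1,2$, respectively. There is a sequence of second-order statistics with $p\to\infty$, $\log n\asymp\log p$ and $g\mathsf T\to0$, for which the other three terms are $O(\mathsf T/\sqrt{\log p})$ and
\[
\rho(W,Z)\ge c\,g\,\mathsf T/(\log\log p)^k .
\]
One can arrange either $g\asymp1$ or $g\asymp\sqrt{\log p}$.
\end{proposition}

\subsection{Gaussian Approximation for $U$-statistics of General Order}

For $a\in[r]$ and $I\ne\emptyset$, let $Y^a_I=\sum_{J\supset I,\,|J|=a}\xi_J$. Write $Ii=I\cup\{i\}$. Define the functions of $X$
\begin{equation}\label{eq:RO}
\begin{aligned}
\mathsf R^{a,s}_{i,j}&=\Big(\sum_{|I|=s,\ I\not\ni i}\E_I(Y^a_{Ii,j})^2\Big)^{1/2}&&(0\le s<a),\\
\mathsf O^{a,s}_j&=\sup\sum_{|I|=s}\sum_{i\notin I}\E_{Ii}\big[Y^a_{Ii,j}f_I(X_I)f'_i(X_i)\big]&&(1\le s<a),
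\end{aligned}
\end{equation}
where the supremum is over $\sum_I\E f_I^2\le1$ and $\sum_i\E(f'_i)^2\le1$. These are the row norms and operator norms of the discrete derivatives of $W_j$. In particular, $\mathsf R^{a,0}_{i,j}=|Y^a_{i,j}|$. Let $\delta$ be the largest $L^{8\log(np)}$-norm of any of the variables in \eqref{eq:RO}.

\begin{theorem}\label{thm:general}
There is a constant $C_r$ depending only on $r$ such that $\rho(W,Z)\le C_r\,g\,\delta\log(np)$.
\end{theorem}

\subsection{Gaussian Approximation for Sums of Independent Vectors}

For $r=1$ the sample size can be removed from the logarithm.

\begin{theorem}\label{thm:sum}
Let $W=\sum_i\xi_i$ be a sum of independent centered vectors with $\|\xi_i\|_\infty\le B$ and $\Var W_j=1$ for all $j$. Then $\rho(W,Z)\le C\,g\,B\log p$ for a universal constant $C$.
\end{theorem}

This is \eqref{eq:cckk} without its last factor, and it matches the lower bounds of \citet{CCKK26}. The cases $p=1,2$ follow by repeating a coordinate.

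\section{Application of Weighted $U$-statistics}\label{sec:weighted}

Consider the jackknife Anderson--Rubin statistics of \citet{MS22}, conditionally on the instruments and with their true variances:
\[
W_j=\sigma_j^{-1}\sum_{i\ne m}\Pi_{im,j}u_{ij}u_{mj}.
\]
Here $\Pi_j$ is an orthogonal projection of rank $K_j\ge K$ with diagonal entries at most $\bar\Pi$, and $\bar\Pi$ is bounded away from one. The errors are centered, uniformly bounded and independent across $i$, with variances bounded away from zero. Constants in this section depend on these bounds.

We have $\sigma_j^2\asymp K_j$, $\|\Pi_j-\diag\Pi_j\|\le1$ and $\sum_m\Pi_{im,j}^2\le\bar\Pi$. Thus $\mathsf O^{2,1}_j$ and $\mathsf R^{2,1}_{i,j}$ are $O(K^{-1/2})$. By Hoeffding's inequality, the $L^{8\log(np)}$-norm of $\mathsf R^{2,0}_{i,j}$ is $O(\{\bar\Pi\log(np)/K\}^{1/2})$. Theorem~\ref{thm:general} gives
\[
\rho(W,Z)\lesssim\frac{g\log(np)\{1+\sqrt{\bar\Pi\log(np)}\}}{\sqrt K}\lesssim\frac{\log^2(np)}{\sqrt K}.
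\]
The bound for the same vector in \citet{Imai25} is $K^{-1/4}\log^2(np)$.

\section{Application of Two-sample $U$-statistics}\label{sec:two}

Pool two samples of comparable sizes from a common bounded density on $\R^d$. The maximum mean discrepancy statistic of \citet{Gre12} is $\sum_{i\ne m}w_{im}h^{-d}k((X_i-X_m)/h)$, where $|w_{im}|\asymp n^{-2}$ and $\sum_{m\ne i}w_{im}=0$. Let $k$ be even, bounded and integrable. Let $W$ collect the standardized statistics for $p$ bandwidths in $[h_-,h_+]$, and suppose that the variance at bandwidth $h$ is at least a constant times $n^{-2}h^{-d}$. Constants in this section depend on these assumptions.

The zero row sums give $\Llin=0$, and Schur's test gives $\Lop\lesssim h_+^{d/2}$. With $q=\infty$, direct evaluation gives $\Lrow\lesssim n^{-1/2}$ and $\Lmax\lesssim n^{-1}h_-^{-d/2}$. Hence
\[
\rho(W,Z)\lesssim g\Big\{h_+^{d/2}\log(np)+\frac{\log^{3/2}(np)}{\sqrt n}+\frac{\log^2(np)}{nh_-^{d/2}}\Big\},
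\]
however finely the bandwidths are spaced.

\section{Concluding Remarks}\label{sec:concl}

For bounded sums, the optimal rate is now known for all $n$ and $p$. For second-order statistics, the logarithmic exponents in \eqref{eq:second} are optimal when $p$ grows like a power of $n$. Three points are not settled here. We have not replaced $\log(np)$ by $\log p$ when $r\ge2$. Our lower bounds for the terms in $\Lrow$ and $\Lmax$ lose powers of $\log\log p$. For $r\ge3$, the parameter $\delta$ involves random operator norms, and we have not found its best bound in terms of deterministic kernel norms.

\newpage
\setcounter{section}{0}
\renewcommand{\thesection}{S\arabic{section}}
\begin{center}{\Large\bf Supplementary Materials: Proofs}\end{center}

Write $\rho_-(V,Z)=\sup_y|\pr(V\le y)-\pr(Z\le y)|$. Replacing $W$ by $(W,-W)$ doubles $p$ and changes neither $g$ nor the variables \eqref{eq:RO}. It therefore suffices to prove Theorems~\ref{thm:general} and~\ref{thm:sum} for $\rho_-$, using only that $\delta$ bounds the $L^{4\log(np)}$-norms of \eqref{eq:RO}. Since $1\le\sum_{a,i}\E(Y^a_{i,j})^2$,
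\begin{equation}\label{eq:dlow}
\delta\ge(rn)^{-1/2}.
\end{equation}
Besides textbook inequalities, we use two classical results.
\begin{itemize}
\item \citet{Pre73}: if $\phi$ is bounded and log-concave, then $z\mapsto\E\phi(z+\sqrt tZ)$ is log-concave.
\item \citet{Ess66}: for a random vector $V$ in $\R^k$ and $B>0$,
$\sup_x\pr(|V-x|\le B)\le C_kB^k\int_{|s|\le1/B}|\E e^{\mathrm is\cdot V}|\,ds$.
\end{itemize}

\section{Auxiliary Results}

The lemmas of this section are proved in Section~\ref{sec:auxproof}.

\subsection{Smoothed orthant indicators}

For $\beta>0$ and $x\in\R^p$, put $x_0=0$ and $\omega_j(x)=e^{\beta x_j}/\sum_{k=0}^pe^{\beta x_k}$ for $0\le j\le p$. Then $\omega_0(x)=\pr(x+\zeta\le0)$, where $\zeta_j=(\Gamma_j-\Gamma_0)/\beta$ and the $\Gamma_j$ are independent standard Gumbel variables. Note that $\E\|\zeta\|_\infty\lesssim\beta^{-1}\log p$. All auxiliary random variables are independent of each other and of $(X,Z)$. The first lemma is standard; see \citet{CCK15,CCKK26} for versions of (i).

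\begin{lemma}\label{lem:gauss}
Let $a>0$.
(i) $\pr(Z\le y+a\one)-\pr(Z\le y)\le ga$ for all $y$.
(ii) If $\zeta'$ is independent of $(V,Z)$ and $\pr(\|\zeta'\|_\infty\le a)\ge3/4$, then $\rho_-(V,Z)\le2\rho_-(V+\zeta',Z+\zeta')+4ga$.
\end{lemma}

For $t\in(0,1]$ let $h_t(z)=\E\omega_0(z+\sqrt tZ)$. Suppressing $t$, define
\begin{gather*}
u_j=-\partial_jh_t=\beta\,\E(\omega_0\omega_j)(z+\sqrt tZ),\qquad U=\sum_ju_j,\qquad m_j=\nabla\log u_j,\\
K_j=-\nabla^2\log u_j,\qquad M_j=u_j(m_jm_j^\top+K_j),\\
H=-\nabla^2h_t,\qquad F=\sum_ju_jm_jm_j^\top,\qquad Q=\nabla^2U,\qquad M=\sum_jM_j=2F-Q.
\end{gather*}
The $j$-th row of $H$ is $\nabla u_j$, and $\partial_jU=\partial_\one u_j$. Part (ii) below serves the same purpose as the curvature estimate of \citet{LM26}, but we derive it from Pr\'ekopa's theorem alone.

\begin{lemma}\label{lem:facet}
(i) We have $0<u_j\le\beta\wedge t^{-1/2}$, $\|m_j\|_1\le3\beta$, $K_j\succeq0$, $\pm\nabla^2u_j\preceq M_j$ and $M\preceq12\beta^2\diag(u)$.

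(ii) We have $\pm\partial_dK_j\preceq10\beta\|d\|_\infty K_j$. Both $\pm\partial_dM_j$ and $\pm\partial_d\nabla^2u_j$ are $\preceq15\beta\|d\|_\infty M_j$. Consequently $u_j$, $K_j$ and $M_j$ change by a factor of at most $e^{15\beta\|d\|_\infty}$ between $z$ and $z+d$.

(iii) There are matrices $N_k(z)\succeq0$ with $\sum_kN_k\preceq M$ and the following property. If $S\in\{H,F/\beta,Q/\beta\}$ and $\beta\|d\|_\infty\le1$, there are numbers $\kappa_k$ with $\sum_k\kappa_k^2\lesssim M(z)[d]$ such that
\[
|e_k^\top\{S(z+d)-S(z)\}v|\le\kappa_kN_k(z)[v]^{1/2}\qquad(k\in[p],\ v\in\R^p).
\]
\end{lemma}

The next lemma is a second-order form of the argument of \citet{Naz03}. Related estimates appear in \citet{GZ26} and \citet{CCKK26}.

\begin{lemma}\label{lem:ridge}
Put $\mathcal C_{jj}=|\sum_k\Sigma_{jk}H_{jk}|$, and $\mathcal C_{jk}=(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\,|H_{jk}|$ for $j\ne k$. Then $\mathcal C_{jk}\lesssim1/t$ for all $j,k$, and for $R\ge1$,
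\[
\sum_{j,k}\mathcal C_{jk}(z)\lesssim\frac{R\,U(z)}{\sqrt t}+\frac{R^2}t\Big\{h_t\Big(z-\frac{\sqrt t}R\one\Big)-h_t(z)\Big\}+\frac{p^2Re^{-R^2/2}}t .
\]
\end{lemma}

\subsection{The entropy correction}

\begin{lemma}\label{lem:correct}
Let $\eps\in\R$ satisfy $0<|\eps|\beta\le1/12$. The equations
\[
z_j=x_j+\eps\log u_j(z)\qquad(j\in[p])
\]
have a unique solution $z=z_t(x)$, which is smooth in $(t,x)$. Put $f_t(x)=h_t(z)+\eps U(z)$.

(i) $\nabla f_t(x)=-u(z)$ and $\partial_tf_t(x)=-\frac12\langle\Sigma,H(z)\rangle$.

(ii) If $L\ge\log(p/t)$, then $h_t(x+|\eps|L\one)-|\eps|\le f_t(x)\le h_t(x-|\eps|L\one)+|\eps|$.

(iii) For $a>0$, $h_t(z-a\one)-h_t(z)\le2\int_0^{2a}U(z_t(x-s\one))\,ds$.
\end{lemma}

Formally, to first order in $\eps$, $f_t$ equals $h_t+\eps\sum_ju_j(1-\log u_j)$, and de Bruijn's identity suggests why a Fisher information will appear. The implicit definition is an inf- or sup-convolution. Its advantage is that the large factors $\log u_j$ do not occur in (i).

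\subsection{A Stein identity for Hoeffding decompositions}

Let $\eta=C_r\delta$, and let $\mathcal G$ be the set of sample points at which all variables \eqref{eq:RO} are at most $\eta$. By Markov's inequality we may fix $C_r\ge\sqrt r$ so that
\begin{equation}\label{eq:good}
\pr(X\notin\mathcal G)\le(np)^{-2r-30}.
\end{equation}
Call $\bx,\bx'\in\mathcal G$ \emph{neighbours} if they differ in at most one entry. For neighbours write $D=W(\bx')-W(\bx)$, so that $\|D\|_\infty\le2r\eta$.

In the next lemma, $M,N_1,\dots,N_p$ are arbitrary positive semidefinite matrix functions of the sample with $\sum_kN_k\preceq M$. Call a symmetric matrix function $S$ \emph{$\gamma$-regular} if, for any neighbours, there are $\kappa_k$ with $\sum_k\kappa_k^2\le\gamma^2M(\bx)[D]$ and
\[
|e_k^\top\{S(\bx')-S(\bx)\}v|\le\kappa_kN_k(\bx)[v]^{1/2}\qquad(k\in[p],\ v\in\R^p).
\]

\begin{lemma}\label{lem:stein}
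There is $c_r>0$ with the following property. Let $\delta\le1$, let $V$ be an $\R^p$-valued function of the sample, and let the entries of $M,S,V$ be bounded by $n^2$. Suppose that, for all neighbours,
\begin{itemize}
\item[(a)] $M(\bx')\preceq2M(\bx)$, and $M$ is $(c_r/\eta)$-regular;
\item[(b)] $S$ is $(\gamma/\eta)$-regular;
\item[(c)] $|v\cdot\{V(\bx')-V(\bx)-S(\bx)D\}|\le\gamma\{M(\bx)[v]+M(\bx)[D]\}$ whenever $\|v\|_\infty\le r\eta$.
\end{itemize}
Then $|\E[W\cdot V]-\E\langle\Sigma,S\rangle|\lesssim\gamma\,\E\langle\Sigma,M\rangle+(1+\gamma)(np)^{-5}$.
\end{lemma}

\begin{lemma}\label{lem:tail}
Let $\delta\le1$, $1\le L\le\log(np)$, $\|v\|_1\le2$ and $\sigma^2=\Sigma[v]$. For a suitable $C$,
\[
\E\big(|v\cdot W|-C(\sigma\sqrt L+\delta L)\big)_+\lesssim(\sigma+\delta)e^{-3L}.
\]
\end{lemma}

\section{Proof of Main Results}

\subsection{Proof of Theorem~\ref{thm:general}}

Let $W^{(t)}=\sqrt{1-t}\,W+\sqrt t\,Z$. The distance $\rho_-(W^{(t)},Z)$ is non-increasing in $t$, because increasing $t$ amounts to rescaling and adding an independent Gaussian vector.

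\begin{proposition}\label{prop:main}
If $1/n\le t_0<1$, then $\rho_-(W^{(t_0)},Z)\lesssim g\,\delta\log(p/t_0)$.
\end{proposition}

This implies Theorem~\ref{thm:general}. For $t_0=1/n$, the left side equals $\rho_-(W+\zeta',Z+\zeta')$ with $\zeta'\sim N(0,\Sigma/(n-1))$. By Lemma~\ref{lem:gauss}(ii) and \eqref{eq:dlow}, removing $\zeta'$ costs $O(g^2/\sqrt n)=O(g\delta\sqrt{\log p})$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Put $L=\log(p/t_0)$ and $\rho_0=\rho_-(W^{(t_0)},Z)$. We may assume $\eta L\le1$, since the claim is otherwise trivial. Let $\theta\in(0,1/12]$ be a small constant depending only on $r$, and take
\[
\eps=\pm\eta/\theta,\qquad\beta=\theta^2/\eta .
\]
Both signs of $\eps$ will be used. Let $\tau$ be uniform on $[0,w]$, where $w\ge|\eps|L$ is chosen in Step~5. No implicit constant depends on $w$, and those in Steps 1--3 do not depend on $\theta$. For $y\in\R^p$ and $t\in[t_0,1]$ set
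\[
\alpha=\sqrt{1-t},\qquad x_t=\alpha W-y+\tau\one,\qquad\Phi(t)=\E f_t(x_t).
\]
Unless indicated, $u,U,H,F,Q,M$ are evaluated at $z=z_t(x_t)$. By Lemma~\ref{lem:correct}(i), for $t<1$,
\begin{equation}\label{eq:deriv}
2\Phi'(t)=\alpha^{-1}\E[W\cdot u]-\E\langle\Sigma,H\rangle .
\end{equation}

\paragraph{Step 1} We bound $\E U$. By Lemma~\ref{lem:correct}(i), the average of $U$ over $\tau$ is $w^{-1}\{f_t(x)-f_t(x+w\one)\}$ with $x=\alpha W-y$. For every $y'$, the quantity $\E h_t(\alpha W-y')=\pr(W^{(t)}+\zeta\le y')$ is within $\rho_0$ of $\pr(Z+\zeta\le y')$. Lemmas~\ref{lem:correct}(ii) and~\ref{lem:gauss}(i) therefore give, uniformly in $y$ and $t$,
\begin{equation}\label{eq:mass}
\E U\le w^{-1}\{g(w+2|\eps|L)+2\rho_0+2|\eps|\}\lesssim\bar g:=g+\rho_0/w .
\end{equation}

\paragraph{Step 2} We apply Lemma~\ref{lem:stein} twice, conditionally on $\tau$. Take neighbours, and let $z$ and $z+d$ be the corresponding solutions. Then
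\[
d=\alpha D+\eps\lambda,\qquad\lambda_j=\log u_j(z+d)-\log u_j(z).
\]
Since $|\eps|\|\lambda\|_\infty\le3\theta\|d\|_\infty$, we have $\|d\|_\infty\le3r\eta$, and so $\beta\|d\|_\infty\le3r\theta^2$. For small $\theta$, Taylor's formula and Lemma~\ref{lem:facet}(ii) give
\[
u_j\lambda_j^2\lesssim M_j[d],\qquad|\lambda_j-m_j\cdot d|\lesssim K_j[d].
\]
By Lemma~\ref{lem:facet}(i), $M[\eps\lambda]\le12\theta^2\sum_ju_j\lambda_j^2\lesssim\theta^2M[d]$. Hence, for small $\theta$,
\begin{equation}\label{eq:dD}
M[d]\le4\alpha^2M[D],\qquad M[d-\alpha D]\lesssim\theta^2\alpha^2M[D].
\end{equation}
By Lemma~\ref{lem:facet}(iii), the matrices $H$, $F/\beta$, $Q/\beta$, and hence $M/\beta$, are $C$-regular as functions of the sample. With Lemma~\ref{lem:facet}(ii), this gives condition (a) for small $\theta$. The entries of all functions used below are at most $n^2$, because $\beta\le\theta^2\sqrt n$.

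Let $\|v\|_\infty\le r\eta$. Using $\pm\nabla^2u_j\preceq M_j$, then $|\eps\nabla u_j\cdot v|\le3r\theta\eta u_j$, and then \eqref{eq:dD} with $0\preceq F\preceq M$ and $|\eps|\theta=\eta$, we get
\begin{align*}
v\cdot\{u(z+d)-u(z)\}&=\alpha v^\top HD+\eps\sum_j(\nabla u_j\cdot v)\lambda_j+O(\eta M[d])\\
&=\alpha v^\top HD+\eps v^\top Fd+O(\eta M[d])\\
&=\alpha v^\top(H+\eps F)D+O(\alpha\eta)(M[v]+M[D]).
\end{align*}
Similarly, $\pm\nabla^2\partial_jU=\pm\partial_\one\nabla^2u_j\preceq15\beta M_j$ and $\pm Q\preceq M$ give
\[
v\cdot\{\nabla U(z+d)-\nabla U(z)\}=v^\top Qd+O(\beta\eta M[d])=\alpha v^\top QD+O(\alpha\theta)(M[v]+M[D]).
\]
So Lemma~\ref{lem:stein} applies with $(V,S,\gamma)=(u,\alpha(H+\eps F),C\alpha\eta)$ and with $(V,S,\gamma)=(\nabla U,\alpha Q,C\alpha\theta)$. Writing $\mathsf m=\E\langle\Sigma,M\rangle$ and $\mathsf f=\E\langle\Sigma,F\rangle\ge0$, and using \eqref{eq:deriv}, we obtain
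\begin{align}
|2\Phi'(t)-\eps\mathsf f|&\lesssim\eta\mathsf m+\alpha^{-1}(np)^{-5},\label{eq:st1}\\
|\alpha^{-1}\E[W\cdot\nabla U]-(2\mathsf f-\mathsf m)|&\lesssim\theta\mathsf m+\alpha^{-1}(np)^{-5}.\label{eq:st2}
\end{align}

\paragraph{Step 3} We bound $\E[W\cdot\nabla U]$. Since $H$ is symmetric and $\Sigma_{jj}=1$,
\[
W\cdot\nabla U=\sum_{j,k}W_jH_{jk}=\sum_jW_j\sum_k\Sigma_{jk}H_{jk}+\frac12\sum_{j\ne k}(W_j+W_k)(1-\Sigma_{jk})H_{jk}.
\]
Apply Lemma~\ref{lem:tail} to $W_j$ and to $W_j+W_k$, whose variance is $2(1+\Sigma_{jk})$. For the excess over the threshold in that lemma, use $\mathcal C_{jk}\lesssim1/t$ and $\delta|H_{jk}|\le3\delta\beta u_j\le3/t$. As $\delta L\le1$, this gives
\[
|\E[W\cdot\nabla U]|\lesssim\sqrt L\,\E\sum_{j,k}\mathcal C_{jk}+\delta L\,\E\sum_{j,k}|H_{jk}|+p^2e^{-3L}/t .
\]
The last term is at most one. The middle term is at most $3L\,\E U$. For the first term, use Lemma~\ref{lem:ridge} with $R=3\sqrt L$, then Lemma~\ref{lem:correct}(iii) and \eqref{eq:mass}. These give $\E\sum_{j,k}\mathcal C_{jk}\lesssim\bar g\sqrt{L/t}$. Therefore
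\begin{equation}\label{eq:drift}
|\E[W\cdot\nabla U]|\lesssim\bar gL/\sqrt t .
\end{equation}

\paragraph{Step 4} We show that $\Phi$ is almost monotone. For small $\theta$, \eqref{eq:st2} and \eqref{eq:drift} yield
\[
\mathsf m\le4\mathsf f+C\bar gL/\sqrt{t(1-t)}.
\]
Insert this in \eqref{eq:st1} and use $(np)^{-5}\le\eta$:
\[
2\sgn(\eps)\Phi'(t)\ge(\theta^{-1}-C)\eta\,\mathsf f-C\eta\bar gL/\sqrt{t(1-t)} .
\]
Now fix $\theta$ so small that the first term on the right is non-negative. The second term is integrable, so
\begin{equation}\label{eq:mono}
\sgn(\eps)\{\Phi(t_0)-\Phi(1)\}\le C\eta\bar gL .
\end{equation}

\paragraph{Step 5} We remove the smoothing. Let $\zeta'=\zeta+\tau\one$. By Lemma~\ref{lem:correct}(ii),
\[
\pr(W^{(t)}+\zeta'\le y-|\eps|L\one)-|\eps|\le\Phi(t)\le\pr(W^{(t)}+\zeta'\le y+|\eps|L\one)+|\eps| .
\]
Use this at $t=t_0$ and $t=1$, together with Lemma~\ref{lem:gauss}(i) and \eqref{eq:mono} for both signs of $\eps$. Since $y$ is arbitrary, $\rho_-(W^{(t_0)}+\zeta',Z+\zeta')\lesssim\delta\bar gL$. By Lemma~\ref{lem:gauss}(ii),
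\[
\rho_0\le C\delta L(g+\rho_0/w)+Cg(w+\delta L).
\]
Taking $w=\max(2C\delta,|\eps|)L$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:second}}

\paragraph{Step 1} Let $q=\infty$. Then $\mathsf R^{1,0}_{i,j}\le\Llin$, $\mathsf R^{2,1}_{i,j}\le\Lrow$ and $\mathsf O^{2,1}_j\le\Lop$. Given $X_i$, the variable $Y^2_{i,j}=\sum_m\xi_{im,j}$ is a sum of independent centered terms. Bernstein's inequality bounds its $L^{8\log(np)}$-norm by $C\{\Lrow\sqrt{\log(np)}+\Lmax\log(np)\}$. Now apply Theorem~\ref{thm:general}.

\paragraph{Step 2} For $q<\infty$ we truncate. Put $\Lambda=\Llin+\Lrow+\Lmax$. Unit variances force $\Lambda\ge n^{-1/2}$. We may assume that $\Lambda\log(np)$ is small, and hence that $n$ is large. We repeatedly use that independent events satisfy
\begin{equation}\label{eq:union}
\min\Big\{1,\sum_m\pr(A_m)\Big\}\le2\,\pr\Big(\bigcup_mA_m\Big).
\end{equation}
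Let $b_i^2=\max_j\sum_m\E_m\xi_{im,j}^2$, $J_{im}=1\{\|\xi_{im}\|_\infty>\Lmax\}$ and $\nu_i=\sum_m\E_mJ_{im}$. Let $\chi_i$, a function of $X_i$, be the indicator of
\[
\{\|\xi_i\|_\infty\le\Llin,\ b_i\le\Lrow,\ \nu_i\le1\}.
\]
By Markov's inequality, each of the three maxima defining the envelopes exceeds its envelope with probability at most $1/n$.

Applying \eqref{eq:union} given $X_i$ shows that $\pr(\nu_i>1)\le2/n$, so $s:=\sum_i\pr(\nu_i>1)\le2$. Let $N$ count the $i$ with $\nu_i>1$ and $\max_mJ_{im}=1$. Then $\E N\ge s/2$, and $\E N^2\le s+s^2\le3s$ because the $\nu_i$ are independent. The second moment method gives $s/12\le\pr(N>0)\le1/n$. With \eqref{eq:union} for the other two conditions, we get $\sum_i\pr(\chi_i=0)\lesssim1/n$. Thus
\[
\widetilde W=\sum_i\chi_i\xi_i+\sum_{i<m}\tilde\xi_{im},\qquad\tilde\xi_{im}=\chi_i\chi_m(1-J_{im})\xi_{im},
\]
satisfies $\pr(\widetilde W\ne W)\lesssim1/n$.

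\paragraph{Step 3} We bound the parameters of $\widetilde W$. By $\E_m\xi_{im}=0$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:newlin}
\Big|\sum_m\E_m\tilde\xi_{im,j}\Big|^2\le\chi_i\Lrow^2(C/n+\nu_i).
\end{equation}
For $f,f'$ as in the definition of $\Lop$,
\[
\sum_{i\ne m}\E|\chi_i\chi_mJ_{im}\xi_{im,j}f_if'_m|\le\Big(\sum_i\E\chi_ib_i^2f_i^2\Big)^{1/2}\Big(\sum_m\E\chi_m\nu_m(f'_m)^2\Big)^{1/2}\le\Lrow.
\]
Neither multiplication by $\chi_i\chi_m$ nor Hoeffding projection increases the operator norm. So the four parameters of $\widetilde W-\E\widetilde W$ with $q=\infty$ are at most constant multiples of $\Lop+\Lrow$, $\Llin+\Lrow$, $\Lrow$ and $\Lmax$, respectively.

\paragraph{Step 4} We compare the two Gaussian limits. The Hoeffding decomposition gives
\[
\Var(W_j-\widetilde W_j)\lesssim\sum_i\E\Big[(1-\chi_i)(\xi_{i,j}^2+b_i^2)+\Big|\sum_m\E_m\tilde\xi_{im,j}\Big|^2+\chi_i\sum_mJ_{im}\|\xi_{im}\|_\infty^2\Big].
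\]
Each of the three terms has expectation $O(\Lambda^2/n)$. For the first, use H\"older's inequality and $\pr(\chi_i=0)\lesssim1/n$. For the second, use \eqref{eq:newlin} and $\E\chi_i\nu_i\le2/n$, which follows from \eqref{eq:union}. For the third, apply \eqref{eq:union} given $X_i$ at every level above $\Lmax$ and integrate. With $A=\max_{i\ne m}\|\xi_{im}\|_\infty$, this bounds it by $2\E[A^2;A>\Lmax]\le2\Lmax^2/n$.

Thus $\Var(W_j-\widetilde W_j)\lesssim\Lambda^2$. Since $W=\widetilde W$ with probability at least $1/2$, also $\|\E\widetilde W\|_\infty\lesssim\Lambda$. Let $(Z,\widetilde Z)$ be Gaussian with the mean and covariance of $(W,\widetilde W)$. Then $\|Z-\widetilde Z\|_\infty\lesssim\Lambda\sqrt{\log(np)}$, both in expectation and with probability at least $1-1/n$. Lemma~\ref{lem:gauss}(i) gives $\rho(\widetilde Z,Z)\lesssim g\Lambda\sqrt{\log(np)}$. The variances of $\widetilde W$ lie in $[1/2,2]$, and $\E\|\widetilde Z-\E\widetilde Z\|_\infty\lesssim g$. Steps 1 and 3 therefore bound $\rho(\widetilde W,\widetilde Z)$ by the right side of \eqref{eq:second}. The triangle inequality finishes the proof. \qed

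\subsection{Proof of Theorem~\ref{thm:sum}}

Let $t_0=p^{-12}$. After adding zero summands, $n\ge1/t_0$. As $\delta\le B$, Proposition~\ref{prop:main} gives $\rho_-(W^{(t_0)},Z)\lesssim gB\log p$. On the remaining interval $[0,t_0]$ we can afford powers of $p$ in every term but one. For that term we integrate in $t$ before taking absolute values, as in Stein's method in dimension one.

\paragraph{Step 1} We set up the interpolation. Let $\beta=1/B$ and $\zeta'=\zeta+BG+\tau\one$, where $G\sim N(0,I_p)$ and $\tau$ is uniform on $[0,w]$. In this proof only, put
\[
h_t(x)=\pr(x+\sqrt tZ+\zeta'\le y),\qquad u_{j,t}=-\partial_jh_t,\qquad\phi_j(x)=\int_0^{t_0}\frac{u_{j,t}(\alpha x)}{2\alpha}\,dt,
\]
with $\alpha=\sqrt{1-t}$. As $u_{j,t}$ is a mixture of translates of $\beta\omega_0\omega_j$,
\begin{equation}\label{eq:loglip}
|\partial_du_{j,t}|\le3B^{-1}\|d\|_\infty u_{j,t}.
\end{equation}
Averaging over $\tau$ and using Lemma~\ref{lem:gauss}(i) gives $\sum_j\E u_{j,t}(\alpha W)\le\bar g:=g+2\rho_-(W,Z)/w$.

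Let $\Sigma_j=\Sigma e_j$ and $W_{-i}=W-\xi_i$. Let $\xi_i'$ be an independent copy of $\xi_i$, and let $s,s'$ be independent and uniform on $[0,1]$. Differentiating in $t$ and using Taylor's formula twice,
\begin{align}
\pr(W^{(t_0)}+\zeta'\le y)-\pr(W+\zeta'\le y)&=\sum_j\E[W_j\phi_j(W)-\Sigma_j\cdot\nabla\phi_j(W)]\notag\\
&=\sum_{i,j}\E\big[\xi_{i,j}\,\xi_i^\top\nabla^2\phi_j(W_{-i}+d_i)(s\xi_i-\xi_i')\big],\label{eq:zero}
\end{align}
where $d_i=s's\xi_i+(1-s')\xi_i'$. So we must estimate $A=\E\nabla^2\phi_j(W_{-i}+d)$ for fixed $d$ with $\|d\|_\infty\le B$.

All $\xi_i$ lie in the range of $\Sigma$ almost surely. On that range put $|v|_*^2=v^\top\Sigma^+v$, with $\Sigma^+$ the pseudoinverse. Then $\sum_i\E|\xi_i|_*^2\le p$, $|\Sigma_j|_*=1$ and $|v_j|\le|v|_*$.

\paragraph{Step 2} We prove that, for $k\ne j$ and $v$ in the range of $\Sigma$,
\begin{equation}\label{eq:trans}
\begin{aligned}
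(1-\Sigma_{jk}^2)^{1/2}\,\E|\partial_v\partial_ku_{j,t}(\alpha W_{-i}+\alpha d)|&\lesssim t^{-1/2}|v|_*,\\
\E|W_{-i}\cdot\nabla u_{j,t}(\alpha W_{-i}+\alpha d)|&\lesssim\sqrt p\,t^{-3/4}.
\end{aligned}
\end{equation}
Let $\mathcal J$ be $\{j\}$ or $\{j,k\}$. Let $\Psi$ be the distribution function of $G'\sim N(0,\Omega)$, where $\Omega=t\Sigma+B^2I$. Let $\varphi$ and $\varphi_2$ be the densities of $G'_{\mathcal J}$ and $\sqrt2G'_{\mathcal J}$. Differentiating the density of $G'$ gives
\[
\Big|\partial_v\prod_{l\in\mathcal J}\partial_l\Psi(x)\Big|\le\varphi(x_{\mathcal J})\,\E\big[|v^\top\Omega^{-1}G'|\bigm|G'_{\mathcal J}=x_{\mathcal J}\big]\lesssim t^{-1/2}|v|_*\varphi_2(x_{\mathcal J}).
\]
Indeed, $v^\top\Omega^{-1}G'$ has standard deviation at most $t^{-1/2}|v|_*$, and its conditional mean is at most this number times the Mahalanobis norm of $x_{\mathcal J}$.

Let $V=\alpha(W_{-i})_{\mathcal J}$ have covariance $\Xi$. Then $\Xi+B^2I\succeq c\,\Sigma_{\mathcal J\mathcal J}$. Symmetrization and $\cos x\le1-2x^2/\pi^2$ on $[-\pi,\pi]$ give $|\E e^{\mathrm ia\cdot V}|\le e^{-\Xi[a]/5}$ for $|a|\le1/B$. By Esseen's inequality,
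\[
\sup_x\E\varphi_2(x-V)\lesssim B^{-|\mathcal J|}\sup_x\pr(|V-x|\le B)\lesssim\det(\Xi+B^2I)^{-1/2}\lesssim\det(\Sigma_{\mathcal J\mathcal J})^{-1/2}.
\]
The first inequality holds because $\varphi_2$ is a mixture of translates of the $N(0,B^2I)$ density. Conditioning on $(\zeta,\tau)$ now gives the first line of \eqref{eq:trans}. For the second, take $\mathcal J=\{j\}$ and use the Cauchy--Schwarz inequality, $\E|W_{-i}|_*^2\le p$ and $\varphi_2\le t^{-1/2}$.

\paragraph{Step 3} We estimate $A$. For $v$ in the range of $\Sigma$, the vector $v^\perp=v-v_j\Sigma_j$ has $v^\perp_j=0$ and $|v_k^\perp|\le(1-\Sigma_{jk}^2)^{1/2}|v|_*$. By \eqref{eq:trans}, $|(v^\perp)^\top Av'|\lesssim p\sqrt{t_0}|v|_*|v'|_*$. Hence
\[
v^\top Av'=v_jv'_jA[\Sigma_j]+O(p\sqrt{t_0}\,|v|_*|v'|_*).
\]
Taking $v=v'=Z$ and averaging gives $A[\Sigma_j]=\langle\Sigma,A\rangle+O(p^2\sqrt{t_0})$. By the heat equation $\partial_tu_{j,t}=\frac12\langle\Sigma,\nabla^2u_{j,t}\rangle$,
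\[
\langle\Sigma,\nabla^2\phi_j(x)\rangle=\big[\alpha u_{j,t}(\alpha x)\big]_{t=0}^{t_0}+\frac12\int_0^{t_0}\big\{\alpha^{-1}u_{j,t}(\alpha x)+x\cdot\nabla u_{j,t}(\alpha x)\big\}dt .
\]
Put $\mu_j(t)=\E u_{j,t}(\alpha W)$ and $\mu_j=\mu_j(0)+\mu_j(t_0)+\int_0^{t_0}\mu_j(t)dt$, so that $\sum_j\mu_j\le3\bar g$. By \eqref{eq:loglip} and \eqref{eq:trans}, $|\langle\Sigma,A\rangle|\lesssim\mu_j+\sqrt p\,t_0^{1/4}$.

\paragraph{Step 4} We conclude. Insert Step~3 in \eqref{eq:zero}, and use $|\xi_{i,j}|\le B$, $\sum_i\E\xi_{i,j}^2=1$ and $\sum_i\E|\xi_i|_*^2\le p$. The absolute value of \eqref{eq:zero} is then at most $CB(\bar g+p^3t_0^{1/4})\lesssim B\bar g$. By Lemma~\ref{lem:gauss}(ii),
\[
\rho_-(W,Z)\le CB\rho_-(W,Z)/w+Cg(w+B\log p).
\]
Take $w=2CB$. \qed

\subsection{Proof of Proposition~\ref{prop:lower}}

Let $N$ be large, $L=\log N$ and $a=N^{-1/2}$. Let $\mathsf G$ be the standardized sum of $N^4$ independent signs. Let $\mathsf P$ be the sum of $N^4$ independent centered Bernoulli$(N^{-4})$ variables. Primes denote independent copies. By the Berry--Esseen theorem and the binomial formula, $\pr(\mathsf G\ge c\sqrt L)$ and $\pr(\mathsf P\ge cL/\log L)$ are at least $N^{-1/4}$. In the four cases, take respectively
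\[
R=a\mathsf G\mathsf G',\qquad a\mathsf P,\qquad a\mathsf P\mathsf G,\qquad a\mathsf P\mathsf P'.
\]
Then $\Var R\le a^2$ and $\pr(R\ge\kappa)\ge N^{-1/2}$, where $\kappa/a$ is a small constant times $L$, $L/\log L$, $L^{3/2}/\log L$ or $L^2/\log^2L$, respectively.

Let $m\in\{1,N\}$. On disjoint sets of observations, build copies $\mathsf G_1,\dots,\mathsf G_m$ of $\mathsf G$ and $R_1,\dots,R_N$ of $R$. Put $W_{jl}=\mathsf G_j+R_l$, so that $p=mN$. The common variance lies in $[1,2]$, so standardization affects only constants. We have $g\asymp\sqrt{\log(em)}$. The parameter appearing in $\mathsf T$ is of order $a$. The others are $O(N^{-2})$, except that $\Lop=O(a)$ in the last two cases and $\Lrow=O(a)$ in the last. This gives the claims about the other terms, and $\kappa\asymp\mathsf T/(\log L)^k$.

With probability at least $1-1/N$ we have $\max_lR_l\ge\kappa$. Since $\kappa/(a\sqrt L)\to\infty$, the maximum of the Gaussian counterparts of the $R_l$ is at most $\kappa/2$ with probability at least $1-1/N$. Let $\mathsf M$ be the maximum of $m$ independent standard normals. Its distribution function is within $C/N$ of that of $\max_j\mathsf G_j$. Hence, for every $s$,
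\[
\pr(\max Z_{jl}\le s)-\pr(\max W_{jl}\le s)\ge\pr(s-\kappa<\mathsf M\le s-\kappa/2)-C/N.
\]
Half of the mass of $\mathsf M$ lies in an interval of length $C/\sqrt{\log(em)}$. So the right side is at least $cg\kappa$ for some $s$. \qed

\section{Proof of Auxiliary Results}\label{sec:auxproof}

\subsection{Proof of Lemma~\ref{lem:gauss}}

(i) Evaluate the weights at $Z-y$. Gaussian integration by parts and $\Sigma_{jk}\le1$ give
\[
g\ge\sum_{j\ge1}\E[Z_j\omega_j]=\beta\,\E\Big[\sum_{j\ge1}\omega_j-\sum_{j,k\ge1}\Sigma_{jk}\omega_j\omega_k\Big]\ge\beta\,\E[\omega_0(1-\omega_0)].
\]
The right side is the derivative of $y\mapsto\E\omega_0(Z-y)$ in direction $\one$. Integrate and let $\beta\to\infty$.

(ii) Let $\Delta(y)=\pr(V\le y)-\pr(Z\le y)$ and $\rho_*=\sup|\Delta|$. If $\|\zeta'\|_\infty\le a$, then $\Delta(y+a\one-\zeta')\ge\Delta(y)-2ga$ by (i). For $\Delta(y)\ge0$ this gives $\E\Delta(y+a\one-\zeta')\ge\frac34\Delta(y)-2ga-\frac14\rho_*$. For $\Delta(y)<0$, argue symmetrically at $y-a\one$. Take the supremum over $y$. \qed

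\subsection{Proof of Lemma~\ref{lem:facet}}

(i) Write $\omega_0\omega_j=e^{-\Theta}$, so that $\nabla\Theta=\beta\{2(\omega_k)_{k\ge1}-e_j\}$. Regard a vector $v$, with $v_0=0$, as a random variable under the weights $\omega$. Then $\nabla^2\Theta[v]=2\beta^2\Var_\omega v$, and its derivative in direction $d$ is $2\beta^3\E_\omega[(v-\E_\omega v)^2(d-\E_\omega d)]$. Thus
\begin{equation}\label{eq:Theta}
|\partial_d\Theta|\le3\beta\|d\|_\infty,\qquad\pm\partial_d\nabla^2\Theta\preceq2\beta\|d\|_\infty\nabla^2\Theta .
\end{equation}
Pr\'ekopa's theorem gives $K_j\succeq0$. Hence $\pm\nabla^2u_j=\pm u_j(m_jm_j^\top-K_j)\preceq M_j$.

Let $\E^j$ be expectation under the law of $z+\sqrt tZ$ tilted by $\omega_0\omega_j$. Then $m_j=-\E^j\nabla\Theta$ and $K_j\preceq\E^j\nabla^2\Theta$. In particular, $K_j[d]\le2\beta^2\|d\|_\infty^2$. With $w_{jk}=1\{j=k\}+2\E^j\omega_k>0$ we have
\begin{equation}\label{eq:w}
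\sum_kw_{jk}\le3,\quad\sum_ju_jw_{jk}\le3u_k,\quad|m_{j,k}|\le\beta w_{jk},\quad K_j[v]\le\beta^2\sum_kw_{jk}v_k^2 .
\end{equation}
It follows that $M_j[v]\le4\beta^2u_j\sum_kw_{jk}v_k^2$, which gives the bound on $M$. Finally, $\beta\omega_0\omega_j(x)$ is at most the logistic density $\beta e^{\beta x_j}/(1+e^{\beta x_j})^2$. This gives $u_j\le\beta\wedge t^{-1/2}$.

(ii) By homogeneity let $\beta\|d\|_\infty=1/5$. By \eqref{eq:Theta}, $1-\partial_d\Theta\ge2/5$ and
\[
\nabla^2\{\Theta-\log(1-\partial_d\Theta)\}\succeq\nabla^2\Theta+\frac{\partial_d\nabla^2\Theta}{1-\partial_d\Theta}\succeq0 .
\]
So $(1+\partial_d)e^{-\Theta}$ is log-concave. By Pr\'ekopa's theorem, so is $(1+\partial_d)u_j=u_j(1+m_j\cdot d)$. That is,
\[
K_j+\frac{\partial_dK_j}{1+m_j\cdot d}+\frac{K_jdd^\top K_j}{(1+m_j\cdot d)^2}\succeq0 .
\]
Here $1+m_j\cdot d\in[2/5,8/5]$ and $K_jdd^\top K_j\preceq K_j[d]K_j\preceq\frac2{25}K_j$. Hence $-\partial_dK_j\preceq2K_j$, and the same holds for $-d$. The other two bounds follow from the product rule, $\partial_dm_j=-K_jd$, and
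\[
2|(m_j\cdot v)\,v^\top K_jd|\le K_j[d]^{1/2}\{(m_j\cdot v)^2+K_j[v]\}.
\]
The last assertion follows from Gr\"onwall's inequality.

(iii) Let $N_k=\frac13\sum_jw_{jk}M_j$. Then $\sum_kN_k\preceq M$ and $M_k\preceq3N_k$. The $k$-th rows of $H$ and $Q$ are $\nabla u_k$ and $\nabla\partial_\one u_k$. So for $S=H$ or $Q/\beta$, parts (i) and (ii) bound the increment by $CM_k[v]^{1/2}M_k[d]^{1/2}$, as required.

For $F$, write $e_k^\top Fv=\sum_jm_{j,k}\nabla u_j\cdot v$ and $b_j=m_j(z+d)-m_j(z)$. By (ii) and \eqref{eq:w}, the increment is at most a constant times
\[
\sum_jM_j[v]^{1/2}\big\{\beta w_{jk}M_j[d]^{1/2}+u_j^{1/2}|b_{j,k}|\big\}\lesssim N_k[v]^{1/2}\Big\{\sum_j\Big(\beta^2w_{jk}M_j[d]+\frac{u_jb_{j,k}^2}{w_{jk}}\Big)\Big\}^{1/2}.
\]
For every $v'$ we have $|b_j\cdot v'|^2\lesssim K_j[d]K_j[v']\le\beta^2K_j[d]\sum_kw_{jk}(v_k')^2$. By duality, $\sum_kb_{j,k}^2/w_{jk}\lesssim\beta^2K_j[d]$. The expressions in the last braces therefore sum over $k$ to $O(\beta^2M[d])$. \qed

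\subsection{Proof of Lemma~\ref{lem:ridge}}

Gaussian integration by parts gives $\mathcal C_{jj}=t^{-1/2}|\E[Z_j\beta(\omega_0\omega_j)(z+\sqrt tZ)]|$. Split at $|Z_j|=R$, and on $\{|Z_j|>R\}$ bound $\beta\omega_0\omega_j$ by the logistic density. This gives $\mathcal C_{jj}\le Rt^{-1/2}u_j+t^{-1}Re^{-R^2/2}$, which proves both claims for the diagonal terms.

For the other terms we may assume, by continuity, that $\Sigma$ is invertible. Let $\Psi(y)=\pr(Z\le y)$. Since $h_t(z)=\E\Psi(-(z+\zeta)/\sqrt t)$, it suffices to show that the numbers $c_{jk}=(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\,\partial_j\partial_k\Psi(y)$ lie in $[0,1]$ and satisfy
\begin{equation}\label{eq:fan}
\sum_{j<k}c_{jk}\lesssim R^2\{\Psi(y+\one/R)-\Psi(y)\}+p^2e^{-R^2/2}.
\end{equation}
Write $Z_j=\nu_j\cdot G$, with $G$ standard Gaussian in $\R^p$ and $\nu_j$ linearly independent unit vectors. Let $P(y)=\{x:\nu_j\cdot x\le y_j\text{ for all }j\}$. Fix $j<k$ and let $E$ be the span of $\nu_j$ and $\nu_k$. Let $x^\circ\in E$ satisfy $\nu_j\cdot x^\circ=y_j$ and $\nu_k\cdot x^\circ=y_k$. Let $A=\{x\in E^\perp:x^\circ+x\in P(y)\}$, and let $\gamma(A)$ be its standard Gaussian measure in $E^\perp$. Then
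\[
c_{jk}=(2\pi)^{-1}\sqrt{1-\Sigma_{jk}}\;e^{-|x^\circ|^2/2}\gamma(A)\le e^{-|x^\circ|^2/2}.
\]
This deals with the pairs having $|x^\circ|>R$.

For the remaining pairs, let $T$ be the sector of vectors $a\nu_j+b\nu_k$ with $a,b>0$ and length at most $1/R$. Its angle is at least $\sqrt{1-\Sigma_{jk}}$. The Gaussian density of $E$ on $x^\circ+T$ is at least $e^{-3/2}$ times its value at $x^\circ$. So $c_{jk}\lesssim R^2\pr(G\in x^\circ+A+T)$. For $x\in A$ and $v\in T$, the point of $P(y)$ nearest to $x^\circ+x+v$ is $x^\circ+x$, and $v$ determines $\{j,k\}$. The sets $x^\circ+A+T$ are therefore disjoint for different pairs, and they lie in $P(y+\one/R)\setminus P(y)$. This proves \eqref{eq:fan}. \qed

\subsection{Proof of Lemma~\ref{lem:correct}}

The map $z\mapsto x+\eps\log u(z)$ is a $\frac14$-contraction for $\|\cdot\|_\infty$. This gives existence and uniqueness, and smoothness follows from the implicit function theorem.

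(i) Take total differentials in the defining equations, multiply by $u_j$ and sum. This gives $u\cdot dz=u\cdot dx+\eps\,dU$. Hence $df=(\partial_th_t)(z)\,dt-u\cdot dx$, and $\partial_th_t=-\frac12\langle\Sigma,H\rangle$.

(ii) Let $\Psi(y)=h_t(x+y)+\eps\sum_je^{y_j/\eps}$. Its only critical point is $z-x$, where its value is $f_t(x)$. On a large cube $[-R,R]^p$ we have $|\log u_j(x+y)|\le|\log u_j(x)|+3\beta R<R/|\eps|$. So on the faces $y_j=\pm R$, the derivative $\partial_j\Psi=e^{y_j/\eps}-u_j(x+y)$ has the sign of $y_j/\eps$. It follows that $\sgn(\eps)\Psi$ attains its minimum over every large cube in the interior, hence at $z-x$.

Comparing with $y=-\eps L\one$ and using $pe^{-L}\le1$ gives
\[
\sgn(\eps)\{f_t(x)-h_t(x-\eps L\one)\}\le|\eps|.
\]
Also $\log u_j\le L$, $h_t$ is decreasing and $U\ge0$. These give $\sgn(\eps)\{f_t(x)-h_t(x+\eps L\one)\}\ge0$. The two inequalities imply (ii) for either sign of $\eps$.

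(iii) The derivative $\dot z$ of $s\mapsto z_t(x+s\one)$ satisfies $\|\dot z-\one\|_\infty\le\|\dot z\|_\infty/4$. So its entries lie in $[2/3,4/3]$, and $z_t(x-2a\one)\le z-a\one$. Thus the left side of (iii) is at most $h_t(z_t(x-2a\one))-h_t(z_t(x))$. Integrate along the path. \qed

\subsection{Proof of Lemma~\ref{lem:stein}}

Let $X'$ be an independent copy of $X$, and let $X^I$ be $X$ with the entries in $I$ replaced by those of $X'$. Put
\[
D_i=W(X^i)-W(X)=\sum_a\{Y_i^a(X^i)-Y^a_i(X)\},\qquad\chi_i=1\{X,X^i\in\mathcal G\},\qquad\iota=(np)^{-5}.
\]
Matrix functions without an argument are evaluated at $X$.

For $i\in I$ we have $Y^a_I=\prod_{m\in I\setminus i}(1-\E_m)Y^a_i$, so $\|Y^a_{I,j}\|_{L^4}\le2^r$. Each sum below has $O((np)^{r+2})$ scalar terms. Each term is a factor of size $O(n^2)$ times at most two coordinates of $Y$'s. By \eqref{eq:good}, inserting or removing the $\chi_i$ in such a sum changes its expectation by $O(\iota)$. Define
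\[
\mathcal M=\sum_a\sum_{I\ne\emptyset}\E M[Y_I^a(X^I)]<\infty .
\]
Exchanging $X_i$ with $X_i'$ and using $M(\bx')\preceq2M(\bx)$ gives
\begin{equation}\label{eq:swap}
\sum_{a}\sum_{I}\sum_{i\notin I}\E M[Y^a_{Ii}(X^I)]\lesssim\mathcal M+\iota,\qquad\text{and hence}\qquad\sum_i\E M[D_i]\lesssim\mathcal M+\iota .
\end{equation}

\paragraph{Step 1} Let $S$ be any $(\gamma/\eta)$-regular function with entries bounded by $n^2$. Put
\[
T^{ab}_s=\sum_{|I|=s}\E[Y_I^a(X^I)^\top S\,Y^b_I(X^I)],\qquad\Sigma^a=\sum_{|I|=a}\E\xi_I\xi_I^\top.
\]
We claim that, for $1\le s\le a\wedge b$,
\begin{equation}\label{eq:Ts}
T_s^{ab}=1\{a=b\}\binom as\E\langle\Sigma^a,S\rangle+O(\gamma(\mathcal M+\iota)+\iota).
\end{equation}
Since $S$ is symmetric, we may assume $a\ge b$. Let $1\le s<a$. Use $(a-s)Y_I^a=\sum_{i\notin I}Y^a_{Ii}$, and exchange $X_i$ with $X_i'$ in the $i$-th term:
\[
(a-s)T^{ab}_s=\sum_{|I|=s}\sum_{i\notin I}\E[Y^a_{Ii}(X^{Ii})^\top S(X^i)Y^b_I(X^{Ii})].
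\]
If $S(X^i)$ is replaced by $S(X)$, the sum equals $(s+1)T_{s+1}^{ab}$. This is because $Y^b_I-Y^b_{Ii}$ does not depend on the $i$-th entry, while $\E_iY^a_{Ii}=0$. Now $T_a^{aa}=\E\langle\Sigma^a,S\rangle$, and $T^{ab}_{b+1}=0$ for $a>b$. So \eqref{eq:Ts} follows by downward induction once we show that
\[
\mathcal E=\sum_{|I|=s}\sum_{i\notin I}\E[\chi_iY^a_{Ii}(X^{Ii})^\top\{S(X^i)-S(X)\}Y^b_I(X^{Ii})]=O(\gamma(\mathcal M+\iota)).
\]
By regularity, $\chi_i\{S(X^i)-S(X)\}e_k=N_k^{1/2}\lambda_{ik}$ for vectors $\lambda_{ik}$ that depend only on $(X,X_i')$ and satisfy $\sum_k|\lambda_{ik}|^2\le\chi_i(\gamma/\eta)^2M[D_i]$. Thus
\[
\mathcal E=\sum_k\sum_{|I|=s}\sum_{i\notin I}\E\big[Y^a_{Ii,k}(X^{Ii})\;\lambda_{ik}\cdot N_k^{1/2}\{Y^b_I(X^I)+A_{Ii}\}\big],
\]
where $A_{Ii}=Y^b_{Ii}(X^{Ii})-Y^b_{Ii}(X^I)$.

Given $X$, the vector $N_k^{1/2}Y_I^b(X^I)$ is a function of $X'_I$, and $\lambda_{ik}$ is a function of $X_i'$. Apply $\mathsf O_k^{a,s}(X)\le\eta$ to each pair of corresponding coordinates, and then the Cauchy--Schwarz inequality. The part of $\mathcal E$ containing $Y_I^b(X^I)$ is at most
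\[
\eta\Big(\sum_{I,k}\E N_k[Y^b_I(X^I)]\Big)^{1/2}\Big(\sum_{i,k}\E|\lambda_{ik}|^2\Big)^{1/2}
\]
in absolute value. For the other part, condition on $(X,X_i')$. Apply the Cauchy--Schwarz inequality in $(I,X_I')$ with $\mathsf R^{a,s}_{i,k}(X^i)\le\eta$, and then in the remaining variables. This part is at most
\[
\eta\Big(\sum_{I,i,k}\E N_k[A_{Ii}]\Big)^{1/2}\Big(\sum_{i,k}\E|\lambda_{ik}|^2\Big)^{1/2}.
\]
By $\sum_kN_k\preceq M$ and \eqref{eq:swap}, both bounds are $O(\gamma(\mathcal M+\iota))$. This proves \eqref{eq:Ts}.

\paragraph{Step 2} Apply \eqref{eq:Ts} with $S=M$ and $a=b$, and sum over $a$ and $s$. This gives
\[
\mathcal M\le2^r\E\langle\Sigma,M\rangle+Cc_r(\mathcal M+\iota)+C\iota.
\]
For small $c_r$, therefore, $\mathcal M\lesssim\E\langle\Sigma,M\rangle+\iota$.

\paragraph{Step 3} Let $G_i=\sum_aY_i^a/a$. Then $W=\sum_iG_i$, $\E_iG_i=0$, and $\|G_i\|_\infty\le r\eta$ on $\mathcal G$. By exchangeability, (c) and \eqref{eq:swap},
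\begin{align*}
\E[W\cdot V]&=\sum_i\E[G_i(X^i)\cdot\{V(X^i)-V(X)\}]\\
&=\sum_i\E[G_i(X^i)^\top SD_i]+O(\gamma(\mathcal M+\iota)+\iota).
\end{align*}
The last sum equals $\sum_{a,b}T_1^{ab}/a$. By \eqref{eq:Ts}, this is $\E\langle\Sigma,S\rangle$ up to an error of the same order. Step~2 completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:tail}}

Let $\lambda_0=c/(\sigma/\sqrt L+\delta)$ with $c$ small, so that $\lambda_0\le\sqrt n$. For $0\le\lambda\le\lambda_0$ put
\[
\psi(\lambda)=\E\log(1+e^{\lambda v\cdot W-4L}),\qquad\varsigma=(1+e^{4L-\lambda v\cdot W})^{-1}.
\]
Then $\psi'(\lambda)=\E[\varsigma\,v\cdot W]$ and $\E\varsigma\le\psi(\lambda)$. Between neighbours, $\varsigma$ changes by a factor of at most $2$, and by an amount of at most $2\lambda\varsigma|v\cdot D|$. Take $M=\varsigma vv^\top$ and $N_k=|v_k|M/2$. Then $M$ is $C\lambda$-regular, and Lemma~\ref{lem:stein} applies with $V=\varsigma v$, $S=0$ and $\gamma=C\lambda$. It gives
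\[
\psi'(\lambda)\le C\lambda\sigma^2\psi(\lambda)+C\sqrt n\,(np)^{-5}.
\]
For small $c$ we have $C\sigma^2\lambda_0^2\le L$. Gr\"onwall's inequality then yields $\psi(\lambda_0)\lesssim e^L\{e^{-4L}+n(np)^{-5}\}\lesssim e^{-3L}$. Finally, $\E(v\cdot W-4L/\lambda_0)_+\le\psi(\lambda_0)/\lambda_0$. Repeat the argument with $-v$. \qed

\end{document}
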